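\documentclass[letter,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\dfc}{def}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\pen}{pen}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}\newcommand{\cV}{\mathcal V}

\begin{document}
\title{A Deterministic Polynomial-Time Algorithm for\\ Computing Maximum Cliques in Disk Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the maximum clique problem on intersection graphs of disks. For disks of equal radii, polynomial-time algorithms are known in the Euclidean and the hyperbolic plane. For arbitrary radii, the complexity of the problem is a long-standing open question. We show that the problem is in P: given $n$ disks, a deterministic algorithm finds a largest set of pairwise intersecting disks in polynomial time in the worst case. The same holds for hyperbolic disks, and for polynomially bounded integer weights. The algorithm explores a search tree of constant degree and logarithmic depth. Along one branch, every step shrinks the gap between the optimum and its linear relaxation by a constant factor.
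\end{abstract}

\section{Introduction}
Intersection graphs are a standard model for networks whose links arise from proximity. In a \emph{disk graph}, each vertex is a disk in the plane, and two vertices are adjacent if their disks intersect. Equal radii give the unit disk graphs. A hyperbolic disk is a Euclidean disk in the Poincar\'e model, so the class also contains the hyperbolic random graphs that serve as a model of scale-free networks.

We consider the problem of finding a largest set of pairwise intersecting disks. For equal radii, once the farthest pair of the clique is fixed, the remaining candidates induce the complement of a bipartite graph, and a matching algorithm finishes the job. This argument fails for arbitrary radii. Whether the general problem can be solved in polynomial time was asked explicitly in~\cite{Fishkin,AW}, and it is still listed as open in~\cite{Gao}.

\subparagraph{Previous Work.}
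Clark, Colbourn and Johnson~\cite{CCJ} gave the first polynomial-time algorithm for unit disks. Its running time has been reduced to $n^{7/3+o(1)}$~\cite{EKM,KM}, and the disks need not be given~\cite{RS,FFS}. Bl\"asius, Friedrich and Krohmer~\cite{BFK} carried the algorithm over to hyperbolic disks of equal radii. Oh and Oh~\cite{OO} made it much faster on hyperbolic random graphs by first discarding vertices that cannot belong to a maximum clique.

For arbitrary radii, Bonamy et al.~\cite{Bonamy} showed that any two odd cycles in the complement of a disk graph share a vertex or are joined by an edge. From this they obtained an efficient approximation scheme and an exact algorithm with running time $2^{\tilde O(n^{2/3})}$. Keil and Mondal~\cite{KM} solved the problem in $n^{2k+O(1)}$ time when there are $k$ distinct radii. The problem is NP-hard for ellipses~\cite{AW} and for balls in $\mathbb R^3$~\cite{Bonamy}.

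\subparagraph{Our results.}
We give a deterministic algorithm that computes a maximum clique of $n$ given disks in polynomial time (Theorem~\ref{thm:main}). No assumption is made on the radii or the positions. The algorithm needs the disks themselves, and the degree of the polynomial is enormous, so the result classifies the problem and is not meant for implementation.

We look for a maximum independent set in the complement graph, and we measure progress by the gap to the linear relaxation, as in parameterized branching algorithms~\cite{NT,LNRRS}. There, one branching step lowers the gap by a constant amount. Our step lowers it by a constant \emph{fraction}.

To achieve this, we pack odd cycles whose total weight is proportional to the gap. It is then enough to decide one vertex correctly on a constant fraction of these cycles (Section~\ref{sec:algo}). With a constant number of guesses we can predict parts of an optimal solution up to a small error (Section~\ref{sec:approx}). The difficulty is to remove the error altogether (Section~\ref{sec:exact}). For this we draw the cycles on a sphere. If the predicted parts often cross one another, a majority vote among minimum cuts gives a partial solution without errors. Otherwise we find a grid in which every error must extend to a long path. Planarity rules out such paths in at least one of seven explicit places.

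Besides the odd cycle property of~\cite{Bonamy}, we use ball growing~\cite{GVY} and weak regularity~\cite{FK}. Our construction of the grid is in the spirit of the work of Fox and Pach on dense string graphs~\cite{FP}. The topology of the projective plane was used for independent sets of embedded graphs in~\cite{CFHJW}.

\section{Preliminaries}
We write $N(A)$ for the set of vertices with a neighbor in $A$, and $[\,\cdot\,]$ for the indicator of a statement. The notation $O(1)$ hides constants that depend only on parameters fixed in advance.

\subsection{Disks and Caps}
The input consists of $n$ closed disks with rational centers and radii. We enlarge the radii by small rational amounts so that the disks become distinct and disjoint disks remain disjoint. Then we pass to the interiors. This does not change the intersection graph.

A \emph{cap} is a set $p=\{u\in\mathbb S^2:\langle u,x\rangle>\tau\}$ with $|\tau|<\|x\|$. Its \emph{center} is $x/\|x\|$, and its \emph{opposite} is the cap $\bar p=\{u:\langle u,x\rangle<\tau\}$. Caps $p$ and $q$ are disjoint if and only if $p\subseteq\bar q$. Stereographic projection maps the open disk with center $(a,b)$ and radius $r$ to the cap
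\[
\{u: 2au_1+2bu_2+(k-1)u_3>k+1\},\qquad k=a^2+b^2-r^2 .
\]
We obtain distinct caps $D_1,\dots,D_n$ with rational data such that disjoint caps have disjoint closures. Let $H=(V,E)$ be the graph in which $ij$ is an edge if $D_i\cap D_j=\emptyset$. Our task is to find a maximum independent set of $H$.

\subsection{Reduced Graphs}
Let $w$ be real weights on $V$. A \emph{pair} consists of sets $I,O\subseteq V$ with $N(I)\subseteq O$, and its \emph{cost} is $w(O)-w(I)$. Pairs are closed under componentwise union and intersection, and the cost is modular. Removing $I\cap O$ from both sets gives a pair of the same cost, and so does passing to $(V\setminus O,V\setminus I)$. A pair of minimum cost can be found by a minimum cut computation, as can any minimum-weight set that is closed under a list of implications~\cite{Picard}.

We call $(H,w)$ \emph{reduced} if no pair has negative cost. In this case $w\ge0$, and Hall's theorem applied to the bipartite double cover gives a \emph{fractional perfect matching}, that is, a function $m\ge0$ on $E$ with $\sum_{e\ni v}m(e)=w(v)$ for all $v$. The \emph{deficiency} $\dfc(H,w)$ is the minimum of $w(V)-2w(S)$ over all independent sets $S$.

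\begin{lemma}[\cite{NT}]\label{lem:nt}
Let $(I,O)$ be a pair of minimum cost $\lambda$ with $I\cap O=\emptyset$, and let $H_0=H-I-O$. Then $(H_0,w)$ is reduced, and the cost of every pair is at least $\lambda$ plus the cost of its restriction to $H_0$. In particular, $I$ and a maximum-weight independent set of $H_0$ together form one of $H$.
\end{lemma}
\begin{proof}
A pair of negative cost in $H_0$ could be added to $(I,O)$. Given any pair, take its union with $(I,O)$ and then the intersection with $(V\setminus O,V\setminus I)$. Both are minimizers, so by modularity the cost does not increase. The result is the union of $(I,O)$ and the restriction to $H_0$. For the last claim, apply this to the pairs $(S,V\setminus S)$.
\end{proof}

\subsection{Tools}
For a graph with vertex weights $y\ge0$, let $e(X,X')$ be the sum of $y(x)y(x')$ over adjacent $(x,x')\in X\times X'$. We use the weak regularity lemma of Frieze and Kannan. Its proof repeatedly refines a partition along two sets of large discrepancy. The deterministic algorithm of Alon and Naor finds such sets for any real matrix, so vertex weights are allowed.

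\begin{theorem}[\cite{FK,AN}]\label{thm:fk}
Fix $A,\varepsilon>0$. Given a graph with vertex weights of total at most $A$, one can compute in polynomial time a partition into $O(1)$ parts $X_a$ such that, with $d_{ab}=e(X_a,X_b)/(y(X_a)y(X_b))$, every vertex set $F$ satisfies
$\bigl|e(F,F)-\sum_{a,b}d_{ab}\,y(F\cap X_a)\,y(F\cap X_b)\bigr|\le\varepsilon$.
\end{theorem}

We also use two standard topological facts. First, any two non-contractible closed curves in the projective plane intersect. Second, if the boundary of a closed topological disk is divided into four sides, then a curve in the disk from the top to the bottom side intersects every curve in the disk from the left to the right side.

Finally, suppose that a random position on a walk is given. \emph{Cutting the walk at its $k$-quantiles} gives $k$ consecutive subwalks that overlap only in their ends. The random position can be coupled with a uniformly random index in $\{1,\dots,k\}$ so that it lies on the subwalk with that index.

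\section{Polynomial-Time Algorithm for the Maximum Clique Problem}\label{sec:algo}
This section sets up the search tree. Its branching step, Proposition~\ref{prop:branch}, is proved in Sections~\ref{sec:approx} and~\ref{sec:exact}.

\subsection{Drawing the Instance on the Sphere}
Let $ij\in E$, and write $D_i=\{f_i>0\}$ and $D_j=\{f_j>0\}$ with affine functions $f_i,f_j$. Since the closures are disjoint, the caps $\{(1-s)f_i-sf_j>0\}$, $0\le s\le1$, increase from $D_i$ to $\bar D_j$. Their centers trace an arc of a great circle, possibly a single point. Let $\Gamma$ be the plane graph formed by these arcs, for both orientations of all edges. Its vertices are the centers of the caps $D_i,\bar D_i$ and the isolated intersection points of arcs.

The \emph{nodes} are the caps $D_i$ and $\bar D_i$, called \emph{literals}, together with the caps of the above families that are centered at vertices of $\Gamma$. The nodes of one family form a \emph{chain} from $D_i$ to $\bar D_j$. The nodes with a common center are nested and form a \emph{column}. Consecutive nodes of a chain or of a column are joined by a \emph{link}, so each link has a smaller and a larger end. This network has polynomial size, is computed with rational arithmetic, and is invariant under $p\mapsto\bar p$. We write $\bar Z$ for the set of opposites of the nodes in $Z$, and $-X$ for the antipodal image of $X\subseteq\mathbb S^2$.

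A \emph{walk} follows links, and the centers of its nodes trace a walk in $\Gamma$, its \emph{projection}. The opposites of the nodes of a walk $\pi$ form a walk $\bar\pi$. Two walks \emph{touch} if their projections intersect. Then they visit a common column, so a node of one contains a node of the other. A walk \emph{hits} a node set $Z$ if it has a node in $Z$. The set $Z$ \emph{splits} a link if it contains exactly one of its ends, and $s(\pi,Z)$ is the number of links of $\pi$ that $Z$ splits.

For a node set $Z$, let $I(Z)=\{i:D_i\in Z\}$ and $O(Z)=\{j:\bar D_j\in Z\}$. We call $Z$ \emph{closed} if it contains the larger end of a link whenever it contains the smaller end. Then $(I(Z),O(Z))$ is a pair. We call $Z$ \emph{admissible} if its caps pairwise intersect and every node that contains a member of $Z$ belongs to $Z$. An admissible set is closed and has no two opposite nodes.

An odd cycle $C=v_1v_2\cdots v_k$ of $H$ lifts to a closed walk $\tilde C$ that runs along chains through $D_{v_1},\bar D_{v_2},D_{v_3},\dots$ and goes around $C$ twice. It contains the opposite of each of its nodes. The last claim of the next lemma is due to~\cite{Bonamy}.

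\begin{lemma}\label{lem:touch}
The lifts of any two odd cycles touch. Consequently, any two odd cycles of $H$ share a vertex or are joined by an edge.
\end{lemma}
\begin{proof}
The projection of a lift is antipodally symmetric and joins a point to its antipode. It therefore covers a non-contractible closed curve of the projective plane, and two such curves intersect. So there are nodes $p\subseteq q$, where $p$ lies on a chain of one lift that starts at $D_i$, and $q$ lies on a chain of the other that ends at $\bar D_j$. Then $D_i\subseteq\bar D_j$, which means $ij\in E$.
\end{proof}

\subsection{Packing Odd Cycles}
We next show that the deficiency is proportional to the value of a fractional packing of odd cycles. The cycles of the packing are called \emph{wires}, and we identify them with their lifts.

\begin{lemma}\label{lem:wires}
Let $(H,w)$ be reduced. In polynomial time, one can compute odd cycles $C$ with weights $y_C>0$ of total $\nu$, and a fractional perfect matching $m$ with $m(e)\ge\frac12\sum_{C\ni e}y_C$, such that $\nu\le\dfc(H,w)\le160\,\nu$. If $\nu=0$, one can also compute a maximum-weight independent set.
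\end{lemma}
\begin{proof}
Maximize $\nu=\sum_Cy_C$ over nonnegative weights on odd cycles and edges with $\sum_{C\ni v}y_C+\sum_{e\ni v}y_e=w(v)$ for all $v$, and put $m(e)=y_e+\frac12\sum_{C\ni e}y_C$. The dual program minimizes $\sum_vw(v)z_v$ subject to $\ell(uv):=z_u+z_v\ge0$ for all edges and $\ell(C)\ge2$ for all odd cycles. Its separation problem is a shortest odd cycle problem, so both programs can be solved in polynomial time~\cite{GLS}. We have $\sum_em(e)\ell(e)=\nu$. For an independent set $S$,
\begin{equation}\label{eq:uncovered}
w(V)-2w(S)=2\sum_{e:\ e\cap S=\emptyset}m(e).
\end{equation}
Every odd cycle has an edge disjoint from $S$, which gives the lower bound.

For the upper bound, consider the bipartite graph on the literals with an edge $D_u\bar D_v$ of length $\ell(uv)$ and weight $m(uv)$ for each ordered adjacent $u,v$. A set of literals \emph{cuts} this edge if it contains $\bar D_v$ but not $D_u$. Put $\varphi_0(D_v)=-z_v$ and $\varphi_0(\bar D_v)=z_v$, so that $\varphi_0$ increases by $\ell(uv)$ from $D_u$ to $\bar D_v$. Let $X_0=\{\varphi_0>\theta_0\}$ with $\theta_0$ uniform in $(0,1/20)$. It cuts edges of expected weight at most $40\nu$. Let $H_0$ be induced by the vertices with $|z_v|\le\theta_0$. Its edges have length at most $1/10$.

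If $H_0$ is bipartite, put $X_1=X_2=\emptyset$. Otherwise let $\Lambda\ge2$ be the length of a shortest odd cycle of $H_0$. Choose $v_1,v_2$ on this cycle so that each of its vertices is within $\Lambda/4+1/40$ of one of them. By Lemma~\ref{lem:touch}, every odd cycle of $H_0$ has a vertex within $\Lambda/4+1/8$ of $v_1$ or $v_2$. For $k=1,2$, let $\varphi_k(p)$ be $\varphi_0(p)$ minus the distance from $D_{v_k}$ to $p$, measured among the literals of $H_0$. Let $X_k=\{\varphi_k>-\theta_k\}$ with $\theta_k$ uniform in $(2\Lambda/5,\Lambda/2)$.

From $D_u$ to $\bar D_v$, the function $\varphi_k$ increases by an amount in $[0,2\ell(uv)]$. So $X_k$ cuts edges of $H_0$ of expected weight at most $20\nu$. A path from $p$ to $\bar p$ comes from an odd closed walk, so $\varphi_k(p)+\varphi_k(\bar p)\le-\Lambda$, and $X_k$ has no two opposite literals. Since $1/20+\Lambda/4+1/8<2\Lambda/5$, every odd cycle of $H_0$ has a vertex with a literal in $X_1\cup X_2$.

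Decide each vertex $v$ by the first of $X_0,X_1,X_2$ that contains one of its literals, and put $v$ into $S$ if this literal is $D_v$. The undecided vertices induce a bipartite graph. Add one side of it to $S$. The set $S$ is independent, because $D_u\in X_k$ implies $\bar D_v\in X_k$ for each neighbor $v$ of $u$ that is not decided earlier. If an edge $uv$ is disjoint from $S$, and $v$ is decided by $X_k$ no later than $u$, then $X_k$ cuts $D_u\bar D_v$. By~\eqref{eq:uncovered}, the expectation of $w(V)-2w(S)$ is at most $2(40+20+20)\nu$. If $\nu=0$, every choice of the thresholds gives the value $0$.
\end{proof}

\subsection{Reducing the Deficiency by a Constant Factor}
Suppose that $H$ is reduced for unit weights and that $\nu>0$. We rescale all vertex weights to $1/\nu$, so that the wires have total weight $1$ and the deficiency is at most $160$. Each link on the two chains of an edge $e$ gets \emph{capacity} $m(e)$, and the links of columns get capacity $0$. For any node set $Y$, put
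\[
\partial(Y)=\sum_{\text{links}}\text{capacity}\cdot\bigl([\text{larger end}\in Y]-[\text{smaller end}\in Y]\bigr)=\frac{|O(Y)|-|I(Y)|}{\nu}.
\]
The second equality follows by telescoping along chains. If $Z$ is closed, then $\partial(Z)$ is the capacity of the links that $Z$ splits. Hence
\begin{equation}\label{eq:splits}
\textstyle\sum_Cy_C\,s(\tilde C,Z)\le2\,\partial(Z).
\end{equation}
A wire that hits an admissible set also leaves it, so
\begin{equation}\label{eq:hits}
\text{the wires that hit an admissible set $Z$ have weight at most $\partial(Z)$.}
\end{equation}

For the analysis, fix a maximum independent set $S^*$. Extend $\{D_i:i\in S^*\}$ to a maximal set $Z^*$ of pairwise intersecting nodes. It is admissible and contains exactly one of $p,\bar p$ for every node $p$. Also $I(Z^*)=S^*$, and $\partial(Z^*)\le160$ is the deficiency. The nodes of $Z^*$ are called \emph{true}, and the others \emph{false}. A set or walk is true if all its nodes are.

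For a pairwise intersecting node set $Q$, its \emph{price} $\lambda(Q)$ is the minimum of $\partial(Z)$ over admissible $Z\supseteq Q$. Let $\cl(Q)$ be an inclusion-minimal minimizer. To compute it, take the minimal minimizer among the sets that contain $Q$, avoid $\bar Q$, and contain every node that contains one of their members. Deleting all opposite pairs from such a set preserves these conditions and the value of $\partial$, so the result is admissible.

\begin{lemma}\label{lem:closure}
Let $Q$ be true and $Z=\cl(Q)$. Then $Z$ is true and $\lambda(Q)\le160$. The graph $H'=H-I(Z)-O(Z)$ is reduced, and its deficiency is smaller than that of $H$ by $\lambda(Q)$. The set $I(Z)$ and a maximum independent set of $H'$ together form one of $H$.
\end{lemma}
\begin{proof}
Suppose that $Y=Z\setminus Z^*$ is nonempty. Since $Z\cap Z^*$ is admissible and contains $Q$, we have $\partial(Y)<0$. Then the independent set $I(Z)\cup(S^*\setminus O(Z))$ has size $|S^*|+|I(Y)|-|O(Y)|>|S^*|$, a contradiction. Thus $I(Z)\subseteq S^*$ and $O(Z)\cap S^*=\emptyset$, which gives the claims on independent sets and on the deficiency. Also $\lambda(Q)\le\partial(Z^*)$.

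Suppose that $H'$ has a pair $(I',O')$ of negative cost. We may assume $I'\cap O'=\emptyset$. For $i\in I'$, the cap $D_i$ intersects every node of $Z$, since $\bar D_i\notin Z$. Adding to $Z$ all nodes that contain some $D_i$ with $i\in I'$ gives an admissible set with a smaller value of $\partial$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:branch}
There is an absolute constant $c_0>0$ and a polynomial-time algorithm that lists $O(1)$ node sets, one of which is true and has price at least $c_0$.
\end{proposition}

\begin{theorem}\label{thm:main}
Given $n$ disks with rational centers and radii, a maximum clique of their intersection graph can be computed deterministically in polynomial time.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:nt}, we may assume that $H$ is reduced. Apply Lemma~\ref{lem:wires}. If $\nu=0$, we are done. Otherwise compute the list of Proposition~\ref{prop:branch}. For each pairwise intersecting set $Q$ in it, add $I(\cl(Q))$ to the solution and recurse on $H-I(\cl(Q))-O(\cl(Q))$. Stop at depth $\lceil(160/c_0)\ln n\rceil+1$, abandon any branch whose graph is not reduced, and return the largest independent set found.

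By Lemma~\ref{lem:closure}, in each step some child preserves the optimum and multiplies the deficiency for unit weights by at most $1-c_0/160$. This deficiency is an integer between $0$ and $n$. So along some branch it reaches $0$ within the depth bound, and then $\nu=0$. The tree has $O(1)^{O(\log n)}=n^{O(1)}$ vertices.
\end{proof}

A disk of integer weight $k$ can be replaced by $k$ copies, which gives the following.

\begin{corollary}
Given disks with positive integer weights of total $W$, in the Euclidean plane or in the Poincar\'e model of the hyperbolic plane, a maximum-weight clique can be computed in time polynomial in $W$ and the input length.
\end{corollary}

\section{Predicting an Optimal Solution Approximately}\label{sec:approx}
From now on we work with families of walks $\pi$ with weights $y_\pi$. The weight of a set of ordered pairs of walks is the sum of the products $y_\pi y_{\pi'}$. Some hypotheses below refer to $Z^*$ and cannot be checked. If they fail, a subroutine may return anything, and we stop it when it exceeds its bounds on time and output size.

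\subsection{Marking Walks That Touch}
A \emph{marking} of a family selects a subfamily and, for each selected walk $\pi$, one node of $\pi$ or $\bar\pi$, its \emph{mark}. The \emph{weight} of the marking is that of the subfamily. Its \emph{error} is the weight of the walks with false marks.

\begin{lemma}\label{lem:mark}
For all $A,\eta,t>0$ there are $c>0$ and a polynomial-time algorithm with the following property. Suppose that a family has weight at most $A$, that $\sum_\pi y_\pi s(\pi,Z^*)\le A$, and that the pairs $(\pi,\pi')$ in which $\pi$ touches $\pi'$ or $\bar\pi'$ have weight at least $\eta$. Then the algorithm lists $O(1)$ markings of weight at least $c$, and one of them has error at most $t$ times its weight.
\end{lemma}
\begin{proof}
For each such unordered pair, choose nested nodes $p\subseteq p'$, one on each walk or on its opposite. At least one of $\bar p$ and $p'$ is true. Let $r$ be a large constant. Greedily cut the positions of each walk into at most $2r+1$ intervals, called pieces, so that each piece is a single position or contains the positions chosen for partners of weight at most $A/r$.

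Form a graph with one vertex for each piece of $\pi$ and one for its opposite, both of weight $y_\pi$. For each chosen $p\subseteq p'$, join the vertices containing $\bar p$ and $p'$. Represent each vertex by its first node, and let $F$ be the set of vertices represented by false nodes. An edge within $F$ involves a piece with a link split by $Z^*$. Such pieces have total weight at most $A$ and are not single positions. Hence $e(F,F)=O(A^2/r)$, and we choose $r$ so that $e(F,F)\le t^2\eta/4$.

Apply Theorem~\ref{thm:fk} with $\varepsilon=t^2\eta/4$. Then
\[
\textstyle\sum_{a,b}d_{ab}\,y(F\cap X_a)\,y(F\cap X_b)\le t^2\eta/2,\qquad\text{while}\qquad\sum_{a,b}d_{ab}\,y(X_a)\,y(X_b)\ge\eta .
\]
Divide each part into at most $4r+2$ cells, by the index of the piece and by whether it is an opposite. Each cell is a marking, and we list those of weight at least $c$. If all of them had error more than $t$ times their weight, then $y(F\cap X_a)\ge t\,y(X_a)-tc(4r+2)$ for all $a$. For small $c$ this contradicts the two inequalities.
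\end{proof}

\subsection{Closing the Gap with Penalties}
Marks may be wrong, so we impose them only through penalties. For weights $b\ge0$ on the nodes, let $|b|$ be their total, and put
\[
\pen_b(Z)=\textstyle\sum_pb(p)\bigl([p\notin Z]+[\bar p\in Z]\bigr).
\]
The next lemma finds penalties that $Z^*$ hardly pays and under which $Z^*$ is almost a minimum cut.

\begin{lemma}\label{lem:penalty}
For each $\gamma\in(0,1)$, one can list in polynomial time $O(1)$ weightings $b$ with numbers $\lambda_b$ such that $\partial(Z)+\pen_b(Z)\ge\lambda_b$ for all closed $Z$. For one of them, $|b|\le320$, $\pen_b(Z^*)\le\gamma$, and $\lambda_b\ge\partial(Z^*)-\gamma$.
\end{lemma}
\begin{proof}
The weightings are supported on literals. Thus $\Phi_b=\partial+\pen_b$ depends only on the pair $(I(Z),O(Z))$. It equals $|b|$ plus the cost of this pair for the weights $w_b(v)=1/\nu+b(D_v)-b(\bar D_v)$. Let $\lambda_b$ be its minimum over all pairs.

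Put $t=\gamma/640$. Starting from $b=0$, we grow a tree of weightings and list all of them. Along one branch we maintain $\lambda_b\ge|b|$ and $\pen_b(Z^*)\le2t|b|$. Since $\lambda_b\le\Phi_b(Z^*)$, these imply $|b|\le320$, $\pen_b(Z^*)\le\gamma$ and $\Phi_b(Z^*)\le161$.

Suppose that $\lambda_b<\partial(Z^*)-\gamma$. Let $(I,O)$ be a disjoint minimizing pair and $H_b=H-I-O$. For an independent set $S$ of $H_b$, the pair given by $I\cup S$ and its complement has value $\lambda_b+w_b(V(H_b))-2w_b(S)$. This is at least $\partial(Z^*)$, as $S^*$ is maximum. So $\dfc(H_b,w_b)>\gamma$, and Lemma~\ref{lem:wires} gives wires $C$ in $H_b$ with weights $y'_C$ of total at least $\gamma/160$. By Lemma~\ref{lem:nt}, every pair satisfies
\begin{equation}\label{eq:gain}
\Phi_b\ge\lambda_b+\textstyle\frac12\sum_Cy'_C\,s_C,
\end{equation}
where $s_C$ counts the chains of $\tilde C$ with exactly one end selected by the pair. For $Z^*$ this gives $\sum_Cy'_Cs(\tilde C,Z^*)\le322$, and so $\sum_Cy'_C\le161$.

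Any two of these wires touch, so Lemma~\ref{lem:mark} applies. For each listed marking we create a child. Replace each mark by the literal at the larger end of its chain, which keeps true marks true, and add $y'_C$ to the weight of this literal $p$. For any pair, either the new penalty for $p$ is at least $y'_C$, or $p$ is selected and $\bar p$ is not, in which case $s_C\ge2$. By~\eqref{eq:gain}, $\lambda_b$ grows by at least the weight of the marking, which is the growth of $|b|$. For one child, $\pen_b(Z^*)$ grows by at most $2t$ times this weight. Each step adds at least $c$ to $|b|$, so depth $320/c+1$ suffices.
\end{proof}

\subsection{Selecting Stretches That Are Rarely Split}
Put $L=10^4$. For every two wires, equal or not, fix a position on each such that the two nodes lie in a common column. A random partner, drawn according to the weights, defines a random position on a wire $C$. Cut $\tilde C$ at its $L$-quantiles, and call the resulting walks \emph{stretches}. Each has weight $y_C$, so all stretches together have weight $L$. By the union bound over the two positions of a random pair of wires,
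\begin{equation}\label{eq:dense}
\text{if a family omits stretches of weight at most $3500$, its touching pairs have weight at least $0.3$.}
\end{equation}
We may replace some stretches by their opposites. A link of a wire then lies on at most two of its stretches. So the stretches using a link weigh at most four times its capacity, and $\sum_\sigma y_\sigma s(\sigma,Z)\le4\partial(Z)$ for closed $Z$.

Let $b$ satisfy all conclusions of Lemma~\ref{lem:penalty}. Let $\cT$ be a family of marked stretches with error at most $\gamma$. Replace stretches by their opposites so that each contains its mark. Obtain $\hat b$ from $b$ by adding $y_\sigma$ at the mark of each $\sigma\in\cT$, and define, for closed $Z$,
\[
\Psi(Z)=\partial(Z)+\pen_{\hat b}(Z)-\lambda_b .
\]
The value $\Psi(Z)$ is at least the weight of the stretches whose marks lie outside $Z$, and at least $\partial(Z)-161$. Moreover $\pen_{\hat b}(Z^*)\le3\gamma$ and $\Psi(Z^*)\le4\gamma$. Since $\Psi$ is modular and nonnegative, $\Psi(Z\cap Z')\le\Psi(Z)+\Psi(Z')$. The set $Z\setminus\bar Z$ is closed and has the same value of $\Psi$ as $Z$.

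The next lemma gives new capacities under which $Z^*$ is an almost empty cut, while most stretches of $\cT$ still have capacity of their own.

\begin{lemma}\label{lem:capacity}
Let $C_1=6000$. One can compute in polynomial time a family $\cV\subseteq\cT$ that omits weight at most $3400$ from $\cT$, capacities $m'$ on the links, and numbers $\kappa(p)$ on the nodes, such that the following hold. Here $\partial'$ is defined like $\partial$, using $m'$.
\begin{enumerate}
\item[(a)] For each link $e$, the members of $\cV$ that use $e$ have weight at most $m'(e)$.
\item[(b)] For closed $Z$, we have $\partial'(Z)\le C_1\Psi(Z)$, and the members of $\cV$ not contained in $Z$ have weight at most $(C_1+1)\Psi(Z)$.
\item[(c)] For every node set $Y$, we have $\partial'(Y)=C_1\partial(Y)+\kappa(Y)$. If $Y$ is true, then $\kappa(Y)\le3C_1\gamma$. Also $\sum_p|\kappa(p)|\le2C_1(320+L)$.
\end{enumerate}
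\end{lemma}
\begin{proof}
Let $Z$ be a random closed set with any distribution, and let $r=\mathbb E\,\Psi(Z)$. We claim that, after deleting weight at most $1700$ from $\cT$, we have $\sum_\sigma y_\sigma\mathbb E\,s(\sigma,Z)\le2592\,r$. If $r>1$, this follows from $4\partial(Z)\le4(\Psi(Z)+161)$. By continuity we may assume $0<r\le1$.

Let $Z^\cap$ be the intersection of $M=\lfloor1/r\rfloor$ independent copies of $Z$. Then $\mathbb E\,\Psi(Z^\cap)\le1$. So $\sum_\sigma y_\sigma\mathbb E\,s(\sigma,Z^\cap)\le648$, and the stretches not contained in $Z^\cap$ have expected weight at most $649$. Delete each $\sigma$ with $\mathbb P[\sigma\not\subseteq Z]\ge1/(2M)$. Such a stretch leaves $Z^\cap$ with probability at least $1-e^{-1/2}>0.39$, so we delete weight at most $1700$. If all copies but one contain $\sigma$, then $Z^\cap$ splits the same links of $\sigma$ as the remaining copy. Thus $\mathbb E\,s(\sigma,Z^\cap)\ge\frac M2\mathbb E\,s(\sigma,Z)$ for the stretches that are kept. The claim follows from $1/M\le2r$.

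By the minimax theorem, there are $h_\sigma\in[0,y_\sigma]$ with $\sum_\sigma(y_\sigma-h_\sigma)\le1700$ and $\sum_\sigma h_\sigma s(\sigma,Z)\le2592\,\Psi(Z)$ for all closed $Z$. On closed sets, both sides are affine in the indicator vector of $Z$. So these constraints are separated by a minimum cut, and $h$ is found by the ellipsoid method. Let $\cV=\{\sigma:h_\sigma\ge y_\sigma/2\}$. Then
\begin{equation}\label{eq:reserve}
\textstyle\sum_{\sigma\in\cV}y_\sigma s(\sigma,Z)\le C_1\Psi(Z)\qquad\text{for all closed }Z .
\end{equation}

Consider the following flow network. A link has infinite capacity from its smaller to its larger end. In the other direction it has $C_1$ times its original capacity, minus the weight of the members of $\cV$ that use it. The source is joined to each node $p$ with capacity $C_1\hat b(p)$, and $p$ is joined to the sink with capacity $C_1\hat b(\bar p)$. By~\eqref{eq:reserve}, every cut has capacity at least $C_1\lambda_b$. Take a maximum flow. Let $m'(e)$ be $C_1$ times the original capacity of $e$, minus the net flow from its larger to its smaller end. Let $\kappa(p)$ be the flow from $p$ to the sink, minus the flow from the source to $p$.

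Part (a) is the capacity constraint. Part (c) follows from flow conservation and $-C_1\hat b(p)\le\kappa(p)\le C_1\hat b(\bar p)$. Finally, $\kappa(Z)$ is the flow from $Z$ to the sink, plus the flow from the source to the complement of $Z$, minus the value of the flow. Hence $\kappa(Z)\le C_1\pen_{\hat b}(Z)-C_1\lambda_b$, and $\partial'(Z)\le C_1\Psi(Z)$. A stretch not contained in $Z$ has a split link or a mark outside $Z$, which completes (b).
\end{proof}

\section{Turning the Prediction into a Partial Solution}\label{sec:exact}
We now produce node sets with no false node at all. Sections~\ref{sec:vote} and~\ref{sec:barrier} give two ways to do this, and Section~\ref{sec:together} shows that one of them can always be made to apply.

\subsection{Taking a Majority Vote}\label{sec:vote}
A constant number of random walks from a family that is almost entirely true are all true with high probability, and then so is their closure. If the walks touch often, these closures have a large part in common.

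\begin{lemma}\label{lem:vote}
For all $A\ge1$ and $\eta>0$ there are $\gamma',c>0$ and a polynomial-time algorithm with the following property. Suppose that a family has weight at most $A$, its touching pairs have weight at least $\eta$, and its walks that are not true have weight at most $\gamma'$. Suppose also that, for each true admissible $Z$ with $\partial(Z)\le160$, we have $\sum_\pi y_\pi s(\pi,Z)\le A$, and the walks that hit $Z$ have weight at most $A\,\partial(Z)+\gamma'$. Then the algorithm returns a true set of price at least $c$.
\end{lemma}
\begin{proof}
Put $\delta=\eta/(4A^2)$, $r=\lceil16A/\delta\rceil$, $k=\lceil r/\delta\rceil$ and $\gamma'=\min\{1/(8k),\delta/4\}$. A \emph{sample} is the walk $\pi$ with probability $y_\pi/A$, and is empty with the remaining probability. Let $Z$ be $\cl$ of the union of $k$ independent samples, or $\emptyset$ if this union is not pairwise intersecting. Return
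\[
Q=\{p:\mathbb P[p\in Z]\ge1/4\},
\]
which is computed by enumerating all $k$-tuples. The event $\mathcal E$ that all samples are true has probability at least $7/8$. On $\mathcal E$, the set $Z$ is true and $\partial(Z)\le160$ by Lemma~\ref{lem:closure}. Hence $Q$ is true.

Let $a(\pi)$ be the probability that some node of $\pi$ contains a node of a sample. Then $\sum_\pi y_\pi a(\pi)\ge\eta/(2A)$, so the walks with $a(\pi)\ge\delta$ have weight at least $\delta$. Among them, walks of weight at least $\delta/2$ satisfy $\mathbb E\bigl[s(\pi,Z)[\mathcal E]\bigr]\le2A/\delta\le r/8$.

Fix such a walk. Consider its first node that contains a node of a sample, conditioned on there being one, and cut the walk at the $r$-quantiles of this position. Each subwalk has a node containing a node of one of the $k$ samples with probability at least $1-(1-\delta/r)^k>1/2$. For some subwalk, the probability that $\mathcal E$ holds and $Z$ splits one of its links is at most $1/8$. This subwalk lies in $Z$ with probability at least $1/2-1/8-1/8$, so it lies in $Q$. Thus walks of weight at least $\delta/2$ hit $\cl(Q)$, and $A\lambda(Q)\ge\delta/2-\gamma'\ge\delta/4$.
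\end{proof}

\subsection{Finding a Grid}
A \emph{frame} is a closed topological disk in $\mathbb S^2$ whose boundary is a cycle of $\Gamma$, divided into a top, right, bottom and left side, with opposite sides disjoint. A walk \emph{traverses} a frame \emph{vertically} if it has a subwalk whose projection lies in the frame, joins the top to the bottom side, and avoids the left and right sides. Horizontal traversal is defined in the same way. A family is \emph{$\eta$-sparse} if each member touches members of weight at most $\eta$, itself included.

\begin{lemma}\label{lem:slice}
Suppose that members of weight at least $x$ of an $\eta$-sparse family traverse a frame vertically, and $\eta\le x/(6k^2)$. Then one can cut the frame along $k-1$ disjoint top-to-bottom paths into $k$ frames, each traversed vertically by weight at least $x/(3k)$. A walk that traverses the frame horizontally traverses each slice horizontally.
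\end{lemma}
\begin{proof}
Take a minimal traversing subwalk of each member, and order these by their ends on the top side. Those with a common end have weight at most $\eta$. So we can divide the order into $2k-1$ consecutive groups of weight at least $x/(2k)$ without separating equal ends. From each even group, choose a subwalk that does not touch the earlier choices, and cut along a simple top-to-bottom path in its projection. A subwalk of the $j$th odd group lies in the $j$th slice unless it touches a chosen one. This leaves weight at least $x/(2k)-k\eta\ge x/(3k)$. A horizontal traversal passes through every slice, which gives the last claim.
\end{proof}

\begin{lemma}\label{lem:frame}
For each $\varepsilon\in(0,1)$ there are $\rho,\eta_0>0$ with the following property. Let $\cV$ and $\cH$ be $\eta$-sparse families of weight at most $1$, with $\eta\le\eta_0$. Suppose that the touching pairs in $\cV\times\cH$ have weight at least $\varepsilon$. Then one can find in polynomial time a frame that is traversed vertically by weight at least $\rho$ of $\cV$, and horizontally by weight at least $\rho$ of $\cH$.
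\end{lemma}
\begin{proof}
We identify walks with their projections. For $v\in\cV$ and disjoint $a,b\in\cH$, let $v(a,b)$ be the subwalk of $v$ that ends at the first visit to $b$ and starts at the last earlier visit to $a$, if it exists. Suppose that $v$ touches three pairwise disjoint members of $\cH$. Let $b$ be the one whose first visit comes last. Of the other two, let $a$ be the one whose last visit before that moment is earlier. Then the third one, $h$, touches $v(a,b)$.

By convexity, the quadruples of a member of $\cV$ and three members of $\cH$ touching it have weight at least $\varepsilon^3$. Those in which the three are not pairwise disjoint have weight at most $3\eta$. Put $\varepsilon_1=\varepsilon^3/7$. By averaging, there are disjoint $a,b$ such that the pairs $(v,h)$ in which $h$ avoids $a\cup b$ and touches $v(a,b)$ have weight at least $\varepsilon_1$. We find $a,b$ by trying all pairs. Let $\cH'$ consist of the members that avoid $a\cup b$ and touch walks $v(a,b)$ of weight at least $\varepsilon_1/2$. It has weight at least $\varepsilon_1/2$.

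Remove small regular neighborhoods of $a$ and $b$, and consider the annulus between them. Each $v(a,b)$ crosses this annulus, and the points where these walks enter it are cyclically ordered. Let $k=\lceil10/\varepsilon_1\rceil$, and divide the cyclic order into $2k$ groups whose weights are equal up to $O(\eta)$. As in Lemma~\ref{lem:slice}, choose disjoint crossing paths from every second group. They cut the annulus into $k$ rectangles. If $\eta$ is small, the walks that avoid all chosen paths put weight between $\varepsilon_1/(3k)$ and $2/k$ into each rectangle, and the other walks have weight less than $\varepsilon_1/10$.

Hence each $h\in\cH'$ touches walks inside at least three rectangles. It therefore meets two different chosen paths, and so it traverses some rectangle horizontally. One rectangle is traversed in this way by weight at least $\varepsilon_1/(2k)$. Cut it horizontally into three slices as in Lemma~\ref{lem:slice}. The middle slice is bounded by a cycle of $\Gamma$, and it is the desired frame with $\rho=\varepsilon_1/(18k)$.
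\end{proof}

\subsection{Showing That Errors Reach the Boundary}\label{sec:barrier}
A node or link is \emph{over} a frame $P$ if its projection lies in $P$. A set of nodes over $P$ is \emph{closed in $P$} if it is closed with respect to the links over $P$. We write $\partial_P$ and $\partial'_P$ for the sums restricted to these links. Let $U$ be closed in $P$ and have no two opposite nodes. Consider the subsets of $U$ that are closed in $P$ and contain all nodes of $U$ over the boundary of $P$. The \emph{barrier} of $U$ is the inclusion-minimal minimizer of $\partial_P$ among them.

\begin{lemma}\label{lem:barrier}
Every false node of the barrier $B$ is joined to a node over the boundary of $P$ by a walk of false nodes of $B$ along links over $P$.
\end{lemma}
\begin{proof}
Otherwise $B\setminus Z^*$ has a connected component $Y$ with no node over the boundary. All links at $Y$ are over $P$. Since $B$ is closed in $P$ and $Z^*$ is closed, $Z^*\cup Y$ is closed and $B\setminus Y$ is closed in $P$. By minimality, $\partial(Y)=\partial_P(B)-\partial_P(B\setminus Y)<0$. So $S=(S^*\setminus O(Y))\cup I(Y)$ is larger than $S^*$.

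We show that $S$ is independent, which is a contradiction. Suppose that $i\in I(Y)$ is adjacent to $j\in S$. The chain from $D_i$ to $\bar D_j$ lies in $Z^*\cup Y$. This excludes $j\in S^*\setminus O(Y)$. So $j\in I(Y)$, and $\bar D_j$ is true. The chain thus has a link from a node of $Y$ to a true node $q$, and $q\in B$. The node $\bar q$ is false and lies on the chain from $D_j$ to $\bar D_i$, which also lies in $Z^*\cup Y$. Hence $\bar q\in Y\subseteq B$. But $B$ has no two opposite nodes.
\end{proof}

\subsection{Combining the Two Methods}\label{sec:together}
The following lemma either finds the set we want or extends the prediction to more stretches.

\begin{lemma}\label{lem:key}
For each $t\in(0,1)$ there are $\gamma,c>0$ and a polynomial-time algorithm with the following property. It is given a weighting $b$ that satisfies all conclusions of Lemma~\ref{lem:penalty} for $\gamma$, disjoint families $\cT$ and $\cM$ that together omit stretches of weight at most $1$, and marks for all of $\cT$ with error at most $\gamma$. It lists $O(1)$ node sets, and $O(1)$ markings of $\cM$ of weight at least $c$. One of the sets is true and has price at least $c$, or one of the markings has error at most $t$ times its weight.
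\end{lemma}
\begin{proof}
We choose constants in the order $K,\eta,\gamma,c$, where $K$ is large and the others are small. We write $o(1)$ for quantities that tend to $0$ with $\gamma$ when $K$ and $\eta$ are fixed. Assume for a contradiction that nothing listed below has the required property.

\subparagraph{Two sparse families.}
Compute $\cV$, $m'$ and $\kappa$ by Lemma~\ref{lem:capacity}. By (b), all of $\cV$ except weight $o(1)$ is true. If the touching pairs of $\cV$ have weight at least $\eta^2$, we list the set given by Lemma~\ref{lem:vote}, whose hypotheses hold by~\eqref{eq:splits} and~\eqref{eq:hits}. If the pairs of $\cM$ that touch, possibly after one member is replaced by its opposite, have weight at least $\eta^2$, we list the markings given by Lemma~\ref{lem:mark}.

So neither happens. Deleting weight at most $\eta$ from each of $\cV$ and $\cM$ makes both $\eta$-sparse. Apply~\eqref{eq:dense} to $\cV\cup\cM$, with the stretches in their original orientation. It follows that the touching pairs in $\cV\times\cH$ have weight at least $0.05$ for one of the families $\cH\in\{\bar\cV,\cM,\bar\cM\}$. Lemma~\ref{lem:frame}, applied with all weights divided by $L$, gives a frame traversed vertically by $\cV$ and horizontally by $\cH$, each with weight at least an absolute constant $\rho$.

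\subparagraph{A block with small load.}
Cut the frame vertically into $K$ slices, and each of these horizontally into $K$ \emph{blocks}. Each block is traversed in both directions by weight at least $\rho/(3K)$. Put $\beta=\rho/(405K)$. The \emph{load} of a block $\Omega$ is the original capacity of the links over $\Omega$ that $Z^*$ splits, plus the sum of $|\kappa(p)|$ over the nodes over $\Omega$ or $-\Omega$. A node or link is over at most four blocks, so the loads sum to at most an absolute constant. For large $K$, some block $\Omega$ therefore has load at most $t\beta/100$. The algorithm carries out the remaining steps for every block, and we analyze this one.

Cut $\Omega$ vertically along a path $g$ into a left slice $P_1$ and a right slice $P_2$. Independently, cut $\Omega$ horizontally along paths $d_1,d_2$ into slices $P'_1,P'_2,P'_3$, from top to bottom. If $\cH=\bar\cV$, let $\cB_1=\cB_2=\emptyset$. Otherwise, for $k=1,2$, let $\cB_k$ consist of subwalks of distinct members of $\cH$ that traverse $P'_k$ horizontally, of total weight between $\beta$ and $2\beta$. Throughout, a subwalk inherits the weight of its stretch.

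\subparagraph{A reference set.}
Let $Z_0$ be the inclusion-minimal closed set that minimizes $\Psi(Z)$ plus $\sqrt\gamma$ times the weight of the walks of $\cB_1\cup\cB_2$ that hit $Z$. This is a minimum cut problem. The set $Z_0\setminus\bar Z_0$ is also a minimizer, so $Z_0$ has no two opposite nodes. Comparing with $Z^*$ gives $\Psi(Z_0)=o(1)$. Hence $\partial'(Z_0)=o(1)$, and $Z_0$ contains all of $\cV$ except weight $o(1)$. Comparing with $Z_0\cap Z^*$ shows that the walks of $\cB_1\cup\cB_2$ that hit $Z_0$ and have no true node have weight at most $\Psi(Z^*)/\sqrt\gamma=o(1)$.

\subparagraph{Narrow barriers.}
The \emph{corridors} are $P_1$ and $P_2$ and, if $\cH=\bar\cV$, also $-P'_1,-P'_2,-P'_3$. We name the sides of the last three so that $\cV$ traverses every corridor vertically, with weight at least $\rho/(27K)$.

Fix a corridor $P$ and cut it vertically into five slices. Choose families $\cA_1,\dots,\cA_5$ of subwalks of $\cV$ that traverse these slices, from left to right. Each family uses distinct stretches and has weight between $\beta$ and $2\beta$. Compute a maximum flow over $P$ in which a link $e$ has capacity $m'(e)$ from its larger to its smaller end, and infinite capacity in the other direction. Each walk of $\cA_3$ can supply flow at its nodes, and each walk of $\cA_1\cup\cA_5$ can absorb flow at its nodes, in total at most its weight.

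Suppose that the flow has value at least $\beta/20$. Decompose it into weighted paths, and list the set that Lemma~\ref{lem:vote} returns for these paths together with $\cA_2$ and $\cA_4$. We check its hypotheses.
\begin{itemize}
\item Each path touches all of $\cA_2$ or all of $\cA_4$, so the touching pairs have weight at least $\beta^2/20$.
\item A path that is not true starts on a walk that is not true, or it leaves $Z^*$. By (b), such paths have weight $o(1)$.
\item Let $Z$ be true and admissible with $\partial(Z)\le160$. By (c), the flow leaving $Z$ along links is at most $\partial'(Z)\le C_1\partial(Z)+o(1)$. A path enters $Z$ at most once more than it leaves $Z$, which bounds the weighted number of split links by an absolute constant. A path that hits $Z$ either leaves it, or ends on a walk of $\cA_1\cup\cA_5$ that hits $Z$. By~\eqref{eq:hits}, these walks have weight at most $2L\,\partial(Z)$.
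\end{itemize}
The walks of $\cA_2$ and $\cA_4$ satisfy the hypotheses for the same reasons as $\cV$. So the listed set is true and has price at least $c$, contrary to our assumption.

Thus a minimum cut gives a set $W$, closed in $P$, for which three quantities sum to less than $\beta/20$: the value $\partial'_P(W)$, the weight of the walks of $\cA_3$ not contained in $W$, and the weight of the walks of $\cA_1\cup\cA_5$ that hit $W$. Let $B$ be the barrier of $U=W\cap Z_0$. The set $U\setminus B$ has no node over the boundary of $P$, and $\partial(U\setminus B)\ge0$. So (c) gives
\[
\partial'_P(B)=\partial'_P(U)-C_1\partial(U\setminus B)-\kappa(U\setminus B)\le\beta/20+o(1)+\beta/100 .
\]
A walk of $\cA_3$ that lies in $U$ has its ends in $B$. It therefore lies in $B$ or has a link split by $B$. By (a), $B$ contains walks of $\cA_3$ of weight at least $\beta/2$.

Each of $\cA_1$ and $\cA_5$ contains a true walk that does not hit $W$. A false node of $B$ cannot share a column with such a walk, because the true node in this column would be larger and hence would lie in $B$. Together with Lemma~\ref{lem:barrier}, this shows the following.
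\begin{itemize}
\item[$(*)$] From every false node of $B$ over the middle slice of $P$, there is a walk of false nodes of $Z_0$ over $P$ that reaches the top or bottom side of $P$ and avoids its left and right sides.
\end{itemize}

\subparagraph{Seven candidates.}
For a path $X$ of $\Gamma$ that meets the projection of every walk of $\cA_3$, let $Q(P,X)$ be the set of nodes of $B$ whose centers lie on $X$ and in the middle slice of $P$. It is hit by wires of weight at least $\beta/(2L)$. If it is true, its price is at least $\beta/(2L)$ by~\eqref{eq:hits}.

For $i,k\in\{1,2\}$, let $d_k^i$ be the part of $d_k$ from the side of $\Omega$ that belongs to $P_i$ up to its first vertex on $g$. We list the four sets $Q(P_i,d_k^i)$. If $\cH=\bar\cV$, we also list $Q(-P'_l,-g)$ for $l=1,2,3$. By our assumption, each listed set has a false node.

\subparagraph{Two shields.}
A \emph{shield} of type $(i,l)$ is a walk of true nodes outside $Z_0$ over $P_i\cap P'_l$ that joins the left and right sides of $P_i$ and avoids the top and bottom sides of $P'_l$. We claim that there are shields of types $(i,l)$ and $(i,l')$ for some $i$ and some $l<l'$.

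Suppose first that $\cH=\bar\cV$. Apply $(*)$ to a false node of $Q(-P'_l,-g)$, and take the opposite walk. Its nodes are true and lie outside $Z_0$, and it runs in $P'_l$ from $g$ to the left or right side of $\Omega$. Its part after the last visit to $g$ is a shield of type $(1,l)$ or $(2,l)$. Two of the three values of $l$ give the same side.

Now suppose that $\cH$ is $\cM$ or $\bar\cM$. For $k=1,2$, we consider two markings of $\cM$, and list those that have weight at least $\beta/2$. The first selects the walks of $\cB_k$ that hit $Z_0$ and marks their first nodes. The second selects the other walks of $\cB_k$ and marks the opposites of their first nodes. The walks of $\cB_k$ with a link split by $Z^*$ have weight at most four times the load, that is, at most $t\beta/25$. So the first marking has error at most $t\beta/25+o(1)<t\beta/2$. By our assumption its weight is less than $\beta/2$. Then the second marking is listed, and its error exceeds $t\beta/2$. Hence some walk of $\cB_k$ avoids $Z_0$, has a true first node, and has no link split by $Z^*$. It is true, and it contains a shield of type $(1,k)$. This proves the claim.

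\subparagraph{The contradiction.}
Choose $k$ with $l\le k<l'$. The path $d_k^i$ divides $P_i$ into an upper and a lower part. The two shields avoid it. One of them crosses the upper part from left to right, and the other crosses the lower part. Apply $(*)$ to a false node of $Q(P_i,d_k^i)$. The resulting walk goes from $d_k^i$ to the top or bottom side of $P_i$, so it touches one of the shields. Thus some column contains a false node $p\in Z_0$ and a true node $q\notin Z_0$. Since $Z^*$ is closed, $p\subseteq q$. Since $Z_0$ is closed, $q\in Z_0$, a contradiction.
\end{proof}

Lemma~\ref{lem:key} needs marks that are much more accurate than those it returns. We overcome this by keeping marks of $L$ different accuracies, one of which is hardly used.

\begin{proof}[Proof of Proposition~\ref{prop:branch}]
Put $t_1=1/2$. For $j=1,\dots,L$, let $\gamma_j$ and $c_j$ be the constants of Lemma~\ref{lem:key} for $t_j$, and put $t_{j+1}=\min\{t_j,\gamma_j/L^2\}$. Let $c_0=\min_jc_j$. Apply Lemma~\ref{lem:penalty} with $\gamma=\min_j\gamma_j$, and do the following for each listed weighting.

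A \emph{state} gives each stretch a level in $\{0,\dots,L\}$, and gives a mark to each stretch of positive level. Initially all levels are $0$. In a state, for every $j\in\{1,\dots,L\}$, run Lemma~\ref{lem:key} for $t_j$, where $\cT$ consists of the stretches of level greater than $j$ and $\cM$ of those of level less than $j$. Output all node sets that it lists. Each marking that it lists defines a successor state, in which the selected stretches get level $j$ and the new marks. Every transition raises the levels of stretches of weight at least $c_0$. The stretches have weight $L$ and each is raised at most $L$ times, so the tree of states has depth at most $L^2/c_0$ and size $O(1)$.

Take a weighting that satisfies all conclusions of Lemma~\ref{lem:penalty}. Call a transition to level $j$ \emph{accurate} if its marking has error at most $t_j$ times its weight. Follow accurate transitions from the initial state for as long as possible. In the final state, some level $j\ge1$ holds weight at most $1$. The marks on levels greater than $j$ have error at most $t_{j+1}L^2\le\gamma_j$. So the hypotheses of Lemma~\ref{lem:key} hold for this $j$. There is no accurate transition, and hence one of the listed sets is true and has price at least $c_0$.
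\end{proof}

\section{Conclusion}
We have shown that a maximum clique among disks of arbitrary radii can be computed deterministically in polynomial time. The worst-case tractability known for equal radii, in the Euclidean and the hyperbolic plane, therefore does not depend on the radii.

Two questions remain. First, our algorithm uses the disks to build the drawing $\Gamma$. For unit disks and for hyperbolic disks of equal radii, the graph alone is enough~\cite{RS,OO}, and we do not know whether this is so for arbitrary radii. More generally, one may ask for a polynomial-time algorithm for independent sets in all graphs in which any two odd cycles share a vertex or are joined by an edge. Second, the degree of our polynomial comes from repeated use of the regularity lemma and is far too large for practice. An algorithm with a small exponent will need a different branching step.

\end{document}
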